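# The two-constants theorem for the Helmholtz equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A solution of $\Delta u+k^2u=0$ has size $1$ in $\Omega$ and size $\delta$ in $\omega\subset\Omega$. How large can it be near a point $x$? For planar Jordan domains we show that the answer is $\delta^{\alpha_\kappa(x)+o(1)}$, where $\kappa=k/\log(1/\delta)$ and $\alpha_\kappa$ solves an explicit convex variational problem. No convexity, symmetry or boundary regularity is assumed. In every dimension we also show that, for noise above $e^{-ck}$, straight rays decide between Lipschitz stability and no stability at all. As a consequence we identify the best accuracy of any numerical method in the plane, and show that the method of Burman, Nechita and Oksanen attains it.

## 1. The problem and the results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded domain. Let $\omega,B\subset\Omega$ be nonempty open sets with $K:=\overline{B\setminus\omega}\subset\Omega$. Write $L=\Delta+k^2$ with $k\ge0$, and write $\|\cdot\|_V$ for the $L^2(V)$ norm. The stability of unique continuation from $\omega$ to $B$ is measured by
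$$
S(k,\delta)=\sup\big\{\|u\|_B:\ \|u\|_\Omega\le1,\ \ \|u\|_\omega+\|Lu\|_{H^{-1}(\Omega)}\le\delta\big\}.
$$

### Previous results

- For holomorphic functions, the classical two-constants theorem gives the exact Hölder exponent, which is harmonic measure.
- For fixed $k$, the bound $S\le C_k\delta^\beta$ is classical [J, ARRV]. For the Laplace equation, [BNO2] shows that the optimal exponent limits the convergence rate of numerical methods.
- Under convexity assumptions, Hrycak and Isakov [HI] proved an estimate whose Hölder term is damped by a power of $k$; see also [SI]. The source paper [BNO, Lemma 2] proves $S\le C\delta^\beta$ uniformly in $k$ in such a geometry, with an unspecified $\beta$. Finite element rates built on this appear in [BNO, BDE].
- Without convexity, uniformity can fail [J]. The constant can grow faster than any power of $k$ [BNO, Example 4], and it grows exponentially for concentric balls [BM].

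To my knowledge, the joint dependence on $k$ and $\delta$ had not been determined in any geometry where variables do not separate. The literature is cited from memory.

### The exact exponent in the plane

Consider the following hypothesis.

**(P)** $d=2$, the sets $\omega$ and $\Omega$ are Jordan domains, $D:=\Omega\setminus\overline\omega$ is nonempty, and $Z:=\overline D\cap\partial\omega\cap\partial\Omega$ is finite.

Thus $\omega$ may be compactly contained in $\Omega$ or share boundary arcs with it. All planar pairs $(\omega,\Omega)$ in [BNO] satisfy (P).

For $\kappa\ge0$ define the strictly convex function
$$
j(p)=j_\kappa(p)=\int_0^{|p|}\sqrt{\kappa^2+s^2}\,ds,\qquad p\in\mathbb R^2 .
$$
Let $\alpha_\kappa\in C(\overline D\setminus Z;[0,1])\cap H^1_{\rm loc}(D)$ be the function that minimizes $\int j_\kappa(\nabla\alpha)$ under compactly supported perturbations, with boundary values $1$ on $\partial\omega$ and $0$ on $\partial\Omega$ away from $Z$. Section 4 proves that it exists and is unique. Extend it by $1$ to $\overline\omega\cap\Omega$. For $\kappa=0$ it is harmonic measure.

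**Theorem 1.** *Assume (P). If $\delta\to0$ and $k/\log(1/\delta)\to\kappa\in[0,\infty)$, then*
$$
S(k,\delta)=\delta^{\,a(\kappa)+o(1)},\qquad a(\kappa):=\inf_B\alpha_\kappa .
$$
*The lower bound is attained by exact solutions of $Lu=0$ with $\|u\|_{H^2(\Omega)}\le1$.*

### High frequency in every dimension

The remaining regime, $\kappa=\infty$, is governed by two conditions on rays. They are complementary except for borderline contact.

**(R)** For every $x\in K$ and $\xi\neq0$ there is $T\in\mathbb R$ with $[x,x+T\xi]\subset\Omega$ and $x+T\xi\in\omega$.

**(N)** Some closed segment with both endpoints outside $\overline\Omega$ meets $B$ and misses $\overline\omega$.

**Theorem 2.** *Let $d\ge2$, $k\ge0$ and $0<\delta\le1$. The following hold with positive constants independent of $k$ and $\delta$.*

1. *Under (R), $S(k,\delta)\le C(\delta+e^{-ck}\delta^\beta)$. In particular, $S(k,\delta)\asymp\delta$ for $\delta\ge e^{-ck}$.*
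2. *Under (N), $S(k,\delta)\asymp1$ for $\delta\ge e^{-ck}$.*

The geometry of [BNO, Lemma 2] satisfies (R) in every dimension. Containment in the convex hull of $\omega$ does not suffice in general: the centre of a solid torus falls under (N).

**Corollary 3.** *Assume (P) and one of (R), (N). Then, uniformly in $k\ge0$,*
$$
S(k,\delta)=\delta^{\,a(k/\log(1/\delta))+o(1)}\qquad(\delta\to0).
$$
*The function $a$ is continuous. For large $\kappa$ it equals $1$ under (R) and $0$ under (N). The supremum of the Hölder exponents that are valid with a $k$-independent constant is $\min_\kappa a(\kappa)$.*

*If $\Omega$ is convex, then (R) is equivalent to $K\subset\operatorname{conv}\omega$, and (N) holds whenever $B\not\subset\overline{\operatorname{conv}\omega}$.*

### Finite elements

Let $\Omega$ be polyhedral, $k\ge1$ and $kh\le1$. Let $u_h$ be the stabilized finite element approximation of $u\in H^2(\Omega)$ from [BNO, §3], computed from data with error at most $\varepsilon$ in $L^2(\omega)\times H^{-1}(\Omega)$. Put $\|u\|_*=\|u\|_{H^2(\Omega)}+k^2\|u\|_\Omega$.

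**Corollary 4.**

1. *Under (R), if $h\ge e^{-ck}$, then $\|u-u_h\|_B\le C(h\|u\|_*+\varepsilon)$. There is no Hölder loss and no amplification of noise.*
2. *In the setting of Theorem 1, let $\|u\|_*\le k^2$, $\varepsilon=\delta$ and $h\asymp\delta/k^2$. Then $\|u-u_h\|_B\le\delta^{a(\kappa)+o(1)}$. No reconstruction method has a larger worst-case exponent on this class.*

### Method and credit

The functional $\int j_\kappa$ was studied by Magnanini and Talenti [MT] in connection with the complex eikonal equation. Its extremals without critical points are analogues of the limiting Carleman weights of [KSU]. Both the weight and its negative are admissible, which allows matching upper and lower bounds.

The obstacle is that $\alpha_\kappa$ can be constant on open sets with free boundaries, so it cannot itself serve as a weight. The main new step, Proposition 6, removes these plateaus at an arbitrarily small cost. The lower bound then follows Hörmander's scheme of correcting a local peak solution by a weighted estimate.

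Theorem 2 adapts the ideas of geometric control [BLR], analytic propagation of singularities [M] and Gaussian beams [R].

## 2. Reduction to exact solutions

Let $S^0$ be defined like $S$, with the extra constraint $Lu=0$.

**Lemma 5.** *For every bounded open set $V$, uniformly in $k\geq 0$,*
$$
\|v\|_{H^1}\le C\|Lv\|_V,\qquad v\in C_c^\infty(V).\tag{1}
$$
*Moreover, $c\delta\le S^0\le S\le CS^0$ for $\delta\le1$.*

*Proof.* Integration by parts gives Rellich's identity
$$
\operatorname{Re}\int Lv\,\Big(x\cdot\nabla\bar v+\tfrac{d-1}2\bar v\Big)=-\tfrac12\int\big(|\nabla v|^2+k^2|v|^2\big).
$$
With Poincaré's inequality this yields (1). Plane waves give $S^0\ge c\delta$.

Let $u$ be admissible for $S$. By (1) and Hahn–Banach there is $r$ with $Lr=Lu$ in $\Omega$ and $\|r\|_\Omega\le C\|Lu\|_{H^{-1}}\le C\delta$. A fixed multiple of $u-r$ is admissible for $S^0$. Hence $\|u\|_B\le CS^0+C\delta\le C'S^0$. ∎

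## 3. Weights without critical points

In Sections 3–5, $d=2$ and $\kappa$ is fixed. Where $\nabla\phi\ne0$, put $t=|\nabla\phi|$ and $\nu=\nabla\phi/t$, and let $\nu^\perp$ be the rotation of $\nu$ by $\pi/2$. Write $\phi_{\nu\nu}=\phi''(\nu,\nu)$ and $\phi_{\perp\perp}=\phi''(\nu^\perp,\nu^\perp)$. Define
$$
F[\phi]=\mu(t)\phi_{\nu\nu}+\phi_{\perp\perp},\qquad \mu(t)=\frac{t^2}{\kappa^2+t^2}.
$$
Then $F[1-\phi]=-F[\phi]$, and
$$
\operatorname{div}\big((\nabla j)(\nabla\phi)\big)=t^{-1}\sqrt{\kappa^2+t^2}\;F[\phi].\tag{2}
$$

**Proposition 6.** *Let $\omega'\Subset\Omega'$ be smooth Jordan domains, $R=\Omega'\setminus\overline{\omega'}$ and $0<\eta<1/10$. There is $\phi\in C^\infty(\overline R)$, without critical points in $\overline R$, such that $\phi=1$ on $\partial\omega'$, $\phi=0$ on $\partial\Omega'$, $0<\phi<1$ in $R$, and*
$$
F[\phi]\ge0\ \text{ where }\phi\ge2\eta,\qquad F[\phi]\le0\ \text{ where }\phi\le1-2\eta .\tag{3}
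$$

*Proof.* **Step 1: a gradient principle.** Let $U\in C^\infty(\overline R)$ be nonconstant, and constant on each boundary curve. Suppose
$$
\Delta U-(1-m)U_{\nu\nu}=0,\tag{4}
$$
where $m$ is smooth and positive on $\overline R$ and equals $1$ near every critical point of $U$. We claim that $U$ has no critical points, and that $|\nabla U|$ attains both its maximum and its minimum on $\partial R$.

By the maximum principle and Hopf's lemma, $\nabla U$ is a nonzero normal field on each boundary curve. It therefore has winding number $1$ along each.

Near a critical point $U$ is harmonic. So the set of points near which $U$ is constant is open and closed in $R$, and hence empty. The critical points are thus finite in number, and each has negative index. Their indices sum to $1-1=0$, so there are none.

Now write locally $\nabla U=e^\sigma(\cos\theta,\sin\theta)$. Symmetry of the Hessian gives $\partial_\nu\theta=\partial_{\nu^\perp}\sigma$. Equation (4) gives $\partial_{\nu^\perp}\theta=-m\,\partial_\nu\sigma$. Hence
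$$
(\nabla\theta)^\perp=\big(m\,\nu\otimes\nu+\nu^\perp\otimes\nu^\perp\big)\nabla\sigma .
$$
The left side is divergence free. So $\sigma$ solves an elliptic equation without zeroth-order term, and the claim follows.

In particular, the harmonic function $H$ with $H=1$ on $\partial\omega'$ and $H=0$ on $\partial\Omega'$ has $c_0:=\min|\nabla H|>0$.

**Step 2: a modified equation.** Choose $A$ such that
$$
A\,\mu(\eta c_0)\,\eta^2c_0^2>2\eta\|H''\|_\infty.\tag{5}
$$
Choose $f\in C_c^\infty(\mathbb R)$ with $f(1-s)=-f(s)$ such that $f=A$ on $[0,\eta]$, $f\ge0$ on $(-\infty,\frac12]$, and $f=0$ on $[2\eta,1-2\eta]$.

Let $G$ solve $G''=fG'$ with $G(0)=0$ and $G(1)=1$. Its derivative lies between two positive constants. Put
$$
g=G^{-1},\qquad t_0=\eta c_0\,\frac{\inf G'}{\sup G'} .
$$
Choose a smooth function $\tilde\mu$ with $\mu\le\tilde\mu\le1$, with $\tilde\mu=1$ near $0$, and with $\tilde\mu=\mu$ on $[t_0,\infty)$.

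Consider (4) with $m=\tilde\mu(g'(U)|\nabla U|)$ and $U=H$ on $\partial R$. This is a uniformly elliptic quasilinear equation with smooth coefficients. By the Leray–Schauder existence theorem [GT, Theorem 13.8], it has a $C^{2,\gamma}(\overline R)$ solution provided the solutions with boundary data $sH$, $0\le s\le1$, are bounded in $C^1(\overline R)$.

Such solutions are smooth by Schauder theory and lie in $[0,1]$. Their boundary gradients are bounded by the usual exterior-ball barriers for uniformly elliptic operators. Step 1 then bounds the gradient everywhere. Thus $U$ exists, has no critical points, and satisfies $0<U<1$ in $R$.

The function $\phi=g(U)$ has the required boundary values and solves
$$
\tilde\mu(t)\big(\phi_{\nu\nu}+f(\phi)t^2\big)+\phi_{\perp\perp}=0.\tag{6}
$$

**Step 3: the modification of $\mu$ is inactive.** Suppose $\phi-\eta H$ has a negative minimum. It occurs at an interior point, where
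$$
0<\phi<\eta,\qquad \nabla\phi=\eta\nabla H,\qquad \phi''\ge\eta H''.
$$
By (5), the left side of (6) is positive there, a contradiction. So $\phi\ge\eta H$. By symmetry, $1-\phi\ge\eta(1-H)$.

It follows that $|\nabla\phi|\ge\eta c_0$ on $\partial R$. Step 1 gives $|\nabla U|\ge\eta c_0\inf G'$ throughout $R$, so $|\nabla\phi|\ge t_0$. Equation (6) therefore reads $F[\phi]=-\mu(t)f(\phi)t^2$, which gives (3). ∎

We always extend $\phi$ by $1$ in $\omega'$ and by $0$ outside $\Omega'$.

## 4. The weights converge to $\alpha_\kappa$

Assume (P). Call $v\in H^1_{\rm loc}(V)$ a *subminimizer* if
$$
\int\big[j(\nabla v-\nabla\psi)-j(\nabla v)\big]\ge0
$$
for all compactly supported $\psi\in H^1(V)$ with $\psi\ge0$. Splitting a perturbation into positive and negative parts shows that $v$ is a local minimizer exactly when $v$ and $-v$ are both subminimizers.

**Lemma 7 (comparison).** *Let $v_1,v_2\in C(\overline D\setminus Z;[0,1])$. Suppose that $v_1$ and $-v_2$ are subminimizers in $D$, and that $v_1\le v_2$ on $\partial D\setminus Z$. Then $v_1\le v_2$ in $D$.*

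*Proof.* Fix $\epsilon>0$. Put $w=(v_1-v_2-\epsilon)_+$, $p=\nabla v_1$, $q=\nabla v_2$ and
$$
Q=j(p)+j(q)-2j\big(\tfrac{p+q}2\big)\ge0.
$$
The function $j(p)-|p|^2/2$ is $\kappa$-Lipschitz. Hence $Q\ge\frac14|p-q|^2-\kappa|p-q|$, and so
$$
|p-q|^2\le8Q+16\kappa^2.\tag{7}
$$

Let $\chi$ be Lipschitz, with $0\le\chi\le1$ and $\chi=0$ near $Z$. Then $\psi=\chi^2w/2$ has compact support in $D$. On $\{w>0\}$, the gradients of $v_1-\psi$ and $v_2+\psi$ are $p'-z$ and $q'+z$, where
$$
p'=p-\tfrac{\chi^2}2(p-q),\qquad q'=q+\tfrac{\chi^2}2(p-q),\qquad z=w\chi\nabla\chi .
$$
Convexity gives $j(p')+j(q')\le j(p)+j(q)-\chi^2Q$. Including $z$ increases the left side by at most $|z||p-q|+|z|^2+2\kappa|z|$.

Add the two subminimizer inequalities and use (7). For $I=\int_{\{w>0\}}\chi^2Q$ we obtain
$$
I\le C\|\nabla\chi\|_D(\sqrt I+1)+\|\nabla\chi\|_D^2 .
$$
Since $Z$ is finite, there are logarithmic cutoffs with $\chi\to1$ off $Z$ and $\|\nabla\chi\|_D\to0$. By Fatou's lemma, $Q=0$ almost everywhere on $\{w>0\}$. Strict convexity gives $\nabla w=0$. As $w$ vanishes near $\partial D\setminus Z$, we conclude that $w=0$. ∎

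Call a sequence of smooth Jordan domains $\omega_n\Subset\Omega_n$ *approximating* if:

- each compact subset of $\omega$ eventually lies in $\omega_n$;
- each compact subset of $\mathbb R^2\setminus\overline\omega$ eventually misses $\overline{\omega_n}$;
- the same two properties hold for $\Omega$ and $\Omega_n$.

Level curves of interior Riemann maps give *inner* sequences, with $\omega_n\Subset\omega$ and $\Omega_n\Subset\Omega$. Level curves of exterior Riemann maps give *outer* sequences, with $\omega\Subset\omega_n$ and $\Omega\Subset\Omega_n$.

**Proposition 8.** *The function $\alpha_\kappa$ exists and is unique. For any approximating sequence and any $\eta_n\to0$, the functions $\phi_n$ of Proposition 6 converge to $\alpha_\kappa$ locally uniformly in $\Omega$.*

*Proof.* Uniqueness follows from Lemma 7.

**Energy bounds.** Put $v_n=\max(\phi_n,2\eta_n)$. Let $X_n=(\nabla j)(\nabla\phi_n)$ on $\{2\eta_n<\phi_n<1\}$ and $X_n=0$ elsewhere. Then $X_n$ is almost everywhere a subgradient of $j$ at $\nabla v_n$.

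For $\psi\ge0$ compactly supported outside $\overline{\omega_n}$, integration by parts, (2) and (3) give
$$
\int X_n\cdot\nabla\psi\le0.\tag{8}
$$
The boundary term on $\{\phi_n=2\eta_n\}$ has the right sign because the outward normal there is $-\nu$. Thus $v_n$ is a subminimizer outside $\overline{\omega_n}$.

Take $\psi=\chi^2v_n$ in (8), with $\chi\geq0$ a cutoff. This gives
$$
\int\chi^2|\nabla v_n|^2\le2\int\chi|\nabla\chi|\,(\kappa+|\nabla v_n|).
$$
So $v_n$ is bounded in $H^1_{\rm loc}(\mathbb R^2\setminus\overline\omega)$. Symmetrically, $\tilde v_n=\max(1-\phi_n,2\eta_n)$ is a subminimizer in $\Omega_n$ and is bounded in $H^1_{\rm loc}(\Omega)$.

**Compactness.** Since $\phi_n$ has no critical points in the closed ring, its gradient flow shows that $\{\phi_n\ge s\}$ and $\{\phi_n\le s\}$ are connected for $s\in[0,1]$. The first set contains $\omega_n$ and the second is unbounded. Hence, on discs below a fixed size, the extrema of $\phi_n$ are attained on the boundary circle. The same holds for $v=v_n$ and $v=\tilde v_n$.

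Applying Cauchy–Schwarz on circles and integrating in the radius gives
$$
\Big(\operatorname*{osc}_{|x-x_0|<r}v\Big)^2\log\frac{r_0}r\le2\pi\int_{|x-x_0|<r_0}|\nabla v|^2 .
$$
Both $v_n$ and $1-\tilde v_n$ are within $2\eta_n$ of $\phi_n$. By Arzelà–Ascoli, a subsequence of $\phi_n$ converges locally uniformly on $\Omega\cup(\mathbb R^2\setminus\overline\omega)$, a set containing $\overline D\setminus Z$.

The limit $\alpha$ is continuous and lies in $H^1_{\rm loc}(D)$. It equals $1$ on $\omega$ and $0$ outside $\overline\Omega$, so it has the required boundary values.

**Minimality.** Let $0\le\psi\in C_c^\infty(V)$ with $V\Subset D$, and let $\epsilon>0$. For large $n$ we have $|v_n-\alpha|<\epsilon$ on $V$. The set $E_n=V\cap\{v_n>\alpha-\psi+\epsilon\}$ then lies between $\{\psi>2\epsilon\}$ and $\{\psi>0\}$. Testing $v_n$ with $(v_n-\alpha+\psi-\epsilon)_+$ gives
$$
\int_{\{\psi>2\epsilon\}}j(\nabla v_n)\le\int_{E_n}j(\nabla v_n)\le\int_{\{\psi>0\}}j(\nabla\alpha-\nabla\psi).
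$$
Let $n\to\infty$, using weak lower semicontinuity, and then let $\epsilon\to0$. By density, $\alpha$ is a subminimizer.

The same argument with $\tilde v_n$ applies to $1-\alpha$. Hence $\alpha$ is a local minimizer, and uniqueness gives convergence of the whole sequence. ∎

## 5. Proof of Theorem 1

Put $\tau=\log(1/\delta)$. All estimates in this section are asserted for $\tau$ large and $k/\tau$ close to $\kappa$. Constants may depend on the chosen weight, but not on $k$ or $\tau$.

### Two lemmas

**Lemma 9 (Carleman estimate).** *Let $V$ be bounded and open, and let $\eta>0$. Let $\vartheta$ be smooth near $\overline V$, with $0\le\vartheta\le1$, $\nabla\vartheta\ne0$ and $F[\vartheta]\ge0$ on $\overline V$. There is a smooth increasing function $q$, with $s\le q(s)\le s+\eta$ on $[0,1]$, such that $\varphi=q(\vartheta)$ satisfies $F[\varphi]>0$ on $\overline V$ and*
$$
\|e^{\tau\varphi}v\|_V\le C\|e^{\tau\varphi}Lv\|_V,\qquad v\in C_c^\infty(V).\tag{9}
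$$

*Proof.* Take $q(s)=s+\epsilon e^{Ns}$, so that $q''=N(q'-1)$. With $t=|\nabla\vartheta|$, and as long as $q'\le2$,
$$
F[\varphi]=q'F[\vartheta]+q'\big(\mu(q't)-\mu(t)\big)\vartheta_{\nu\nu}+\mu(q't)q''t^2\ge(q'-1)(cN-C).
$$
Choose $N$ large and then $\epsilon$ small.

The rest is the standard commutator proof [LL, §3], with attention to the dependence on $k$. Let $\hbar=1/\tau$. Write $-\hbar^2e^{\tau\varphi}Le^{-\tau\varphi}=P_1+iP_2$ with $P_1,P_2$ symmetric, so that
$$
P_1=-\hbar^2\Delta-|\nabla\varphi|^2-(k/\tau)^2.
$$
Let $P_1^0$ be $P_1$ with $k/\tau$ replaced by $\kappa$. The principal symbols of $P_1^0$ and $P_2$ are $p_1=|\xi|^2-|\nabla\varphi|^2-\kappa^2$ and $p_2=2\xi\cdot\nabla\varphi$.

At their common zeros, $\xi=\pm(\kappa^2+|\nabla\varphi|^2)^{1/2}\nu^\perp$. There,
$$
\{p_1,p_2\}=4\varphi''(\xi,\xi)+4\varphi''(\nabla\varphi,\nabla\varphi)=4(\kappa^2+|\nabla\varphi|^2)F[\varphi]>0 .
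$$
Hence $M(p_1^2+p_2^2)+\{p_1,p_2\}\ge c\langle\xi\rangle^4$ over $\overline V$, for some $M$. Gårding's inequality gives, for $w\in C_c^\infty(V)$,
$$
M\|P_1^0w\|^2+M\|P_2w\|^2+\hbar^{-1}\langle i[P_1^0,P_2]w,w\rangle\ge c\|w\|^2 .
$$
The difference $P_1-P_1^0$ is a small constant. So the same inequality holds for $P_1$, with $2M$ and $c/2$ in place of $M$ and $c$. For $2M\hbar\le1$ it yields $\|(P_1+iP_2)w\|^2\ge\frac c2\hbar\|w\|^2$, which implies (9). ∎

**Lemma 10 (peak solutions).** *Let $\psi$ be smooth near $x_0$, with $\nabla\psi(x_0)\ne0$ and $F[\psi](x_0)>0$. There are solutions of $Lw=0$ with $|w(x_0)|\ge\frac12$ such that, on a fixed disc about $x_0$,*
$$
|w(x)|+\tau^{-1}|\nabla w(x)|\le Ce^{\tau(\psi(x)-\psi(x_0)-c|x-x_0|^2)} .
$$

*Proof.* Normalize so that $x_0=0$, $\psi(0)=0$ and $\nabla\psi(0)=(t,0)$. Put
$$
\lambda=\sqrt{t^2+k^2/\tau^2},\qquad \zeta=(t,i\lambda),\qquad\zeta^\perp=(-i\lambda,t),
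$$
and $\zeta(z)=\zeta\cos z+\zeta^\perp\sin z$. Then $\zeta(z)\cdot\zeta(z)=-k^2/\tau^2$ for all $z\in\mathbb C$.

The quadratic forms $\operatorname{Re}(b\,x\cdot\zeta^\perp)^2$, $b\in\mathbb C$, are exactly the real forms $X$ with $t^2X_{11}+\lambda^2X_{22}=0$. Since $F[\psi](0)>0$, we can therefore write
$$
\psi''(0)(x,x)=\gamma|x|^2+\operatorname{Re}y^2,\qquad y=b\,x\cdot\zeta^\perp,
$$
with $b$ bounded and $\gamma\ge\gamma_0>0$. Define
$$
w(x)=\sqrt{\frac\tau{2\pi}}\int_{-1}^1e^{\tau(x\cdot\zeta(bs)-s^2/2)}\,ds .
$$
Then $Lw=0$ and $w(0)\to1$. For complex $|s|\le2$, the phase equals
$$
x\cdot\zeta+\tfrac12y^2-\tfrac12(s-y)^2+O(|x||s|^2).
$$

For small $|x|$, move the contour to the line $\operatorname{Im}s=\operatorname{Im}y$, adding two short vertical pieces. On the horizontal piece, $r=s-y$ is real. The real part of the phase is then at most
$$
tx_1+\tfrac12\operatorname{Re}y^2+C|x|^3-\tfrac14r^2\le\psi(x)-\tfrac14\gamma_0|x|^2-\tfrac14r^2 .
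$$
On the vertical pieces it is at most $-\frac14$, while $\psi(x)-\frac14\gamma_0|x|^2\ge-\frac18$. This bounds $w$. Differentiating in $x$ inserts a factor $O(\tau)$. ∎

### The upper bound

Fix $\epsilon>0$. By Proposition 8, an inner approximating sequence provides $\omega',\Omega',\phi$ and $\eta\le\epsilon$ such that $K\subset\Omega'$ and $|\phi-\alpha_\kappa|\le\epsilon$ on $K$.

Apply Lemma 9 to $\vartheta=\phi$ on $V=\{2\eta<\phi<1\}$. Choose $\chi\in C_c^\infty(V)$ equal to $1$ near the compact set $\{\phi\ge3\eta\}\setminus\omega$.

Let $Lu=0$, $\|u\|_\Omega\le1$ and $\|u\|_\omega\le e^{-\tau}$. The part of $\operatorname{supp}\nabla\chi$ where $\phi\ge3\eta$ is a compact subset of $\omega$, and $\varphi\le1+\eta$ there. On the rest of that support, $\varphi\le4\eta$. By (9) and Caccioppoli's inequality,
$$
\|e^{\tau\varphi}\chi u\|_V\le C\|e^{\tau\varphi}[L,\chi]u\|_V\le C\tau\big(e^{(1+\eta)\tau}e^{-\tau}+e^{4\eta\tau}\big).
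$$
On $\{\phi<3\eta\}$ we use $\|u\|_\Omega\le1$ directly. Together these give $\|e^{\tau\phi}u\|_K\le C\tau e^{4\eta\tau}$, and hence
$$
\|u\|_B\le\delta+C\tau\,\delta^{a(\kappa)-5\epsilon}.
$$
Since $a(\kappa)\le1$ and $\epsilon$ is arbitrary, Lemma 5 gives $S\le\delta^{a(\kappa)+o(1)}$.

### The lower bound

Fix $x_0\in B$. It suffices to construct admissible solutions with $\|u\|_B\ge\delta^{\alpha_\kappa(x_0)+o(1)}$. If $\alpha_\kappa(x_0)=1$, the plane wave $c\delta e^{ikx_1}$ does this.

Otherwise fix $\epsilon>0$. An outer approximating sequence provides $\omega',\Omega',\phi$ and $\eta\le\epsilon$ with
$$
\phi(x_0)\le\alpha_\kappa(x_0)+\epsilon,\qquad\phi(x_0)<1-3\eta .
$$
By (3), Lemma 9 applies to $\vartheta=1-\phi$ on $\{2\eta<\vartheta<1\}$. Put $\psi=q(\max(\vartheta,3\eta))$ on $\Omega'$. We claim that
$$
\|e^{\tau\psi}v\|_{\Omega'}\le C\|e^{\tau\psi}Lv\|_{\Omega'},\qquad v\in C_c^\infty(\Omega').\tag{10}
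$$
Indeed, $\psi\ge q(3\eta)$ everywhere, so (1) gives
$$
e^{\tau q(3\eta)}\|v\|_{H^1}\le C\|e^{\tau\psi}Lv\|_{\Omega'}.\tag{11}
$$
This controls the region $\{\vartheta\le3\eta\}$. For the remaining region, apply (9) to $\chi_1(\vartheta)v$, where $\chi_1=0$ near $(-\infty,2\eta]$ and $\chi_1=1$ on $[3\eta,\infty)$. The commutator is supported in $\{\vartheta\le3\eta\}$ and is bounded by (11). This proves (10).

Put $\Psi=\psi-\psi(x_0)$. Take $w$ from Lemma 10, and a cutoff $\chi$ supported in a small disc about $x_0$ and equal to $1$ near $x_0$. Then
$$
\|e^{-\tau\Psi}L(\chi w)\|_{\Omega'}\le Ce^{-c\tau}.
$$
By (10) and Hahn–Banach there is $r$ with
$$
Lr=L(\chi w)\ \text{ in }\Omega',\qquad\|e^{-\tau\Psi}r\|_{\Omega'}\le Ce^{-c\tau}.
$$
Thus $u_1=\chi w-r$ solves $Lu_1=0$ in $\Omega'$, and $\|e^{-\tau\Psi}u_1\|_{\Omega'}\le C$.

Let $V_\tau$ be the disc of radius $1/\tau$ about $x_0$. Since $k/\tau$ is bounded, the rescaled interior estimate gives $\frac12\le|w(x_0)|\le C\tau\|w\|_{V_\tau}$. Also $\|r\|_{V_\tau}\le Ce^{-c\tau}$. Hence $\|u_1\|_B\ge c/\tau$.

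Set $u=e^{\tau(\psi(x_0)-1-5\eta)}u_1$. We have $\psi\le1+\eta$ on $\Omega'$, $\psi\le4\eta$ on $\omega$, and $\psi(x_0)\ge1-\phi(x_0)$. Therefore
$$
\|u\|_{\Omega'}\le Ce^{-4\eta\tau},\qquad\|u\|_\omega\le Ce^{-\eta\tau}\delta,\qquad\|u\|_B\ge c\tau^{-1}\delta^{\alpha_\kappa(x_0)+6\epsilon}.
$$
Since $\Omega\Subset\Omega'$, interior regularity gives $\|u\|_{H^2(\Omega)}\le C\tau^2e^{-4\eta\tau}\le1$ for large $\tau$. Letting $\epsilon\to0$ and taking the infimum of $\alpha_\kappa(x_0)$ over $B$ completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

For $k\ge1$, $(x,\xi)\in\mathbb R^{2d}$ and $t\in\mathbb R$, put
$$
g^t_{x,\xi}(y)=\Big(\frac k\pi\Big)^{d/4}(1+it)^{-d/2}\exp\Big(ik\xi\cdot(y-x)+\frac{ikt}2(1-|\xi|^2)-\frac{k|y-x-t\xi|^2}{2(1+it)}\Big).
$$
These Gaussians solve $\partial_tg^t=\frac i{2k}Lg^t$, which is a unitary evolution. Define $W_tv(x,\xi)=(k/2\pi)^{d/2}\langle v,g^t_{x,\xi}\rangle$. Plancherel's theorem gives
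$$
\int|W_0v|^2d\xi=\Gamma*|v|^2,\qquad\int|W_0v|^2dx=\Gamma*|\mathcal Fv|^2.\tag{12}
$$
Here $\Gamma(y)=(k/\pi)^{d/2}e^{-k|y|^2}$, and $\mathcal F$ is the unitary Fourier transform with phase $e^{-ik\xi\cdot y}$. In particular, every $W_t$ is an isometry into $L^2(\mathbb R^{2d})$.

### Part 1

We first show that solutions of $Lu=0$ satisfy
$$
\|u\|_K\le C\|u\|_\omega+Ce^{-ck}\|u\|_\Omega .\tag{13}
$$
This is trivial for $k\le1$, so let $k\ge1$ and $\|u\|_\Omega=1$.

Write $K_\rho$ for the closed $\rho$-neighbourhood of $K$, and $\Lambda=\{\frac12\le|\xi|\le2\}$. By (R) and compactness, we can choose $\rho\in(0,1)$, a cutoff $\chi\in C_c^\infty(\Omega)$, a finite cover of $K_\rho\times\Lambda$ by bounded open sets $N_i$, and times $T_i$, such that for $(x,\xi)\in N_i$:

- $\chi=1$ within distance $2\rho$ of the segment $[x,x+T_i\xi]$;
- the ball of radius $\rho$ about $x+T_i\xi$ lies in $\omega$.

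Put $v=\chi u$.

**Frequencies in $\Lambda$.** Since $\langle u,L(\chi g^t)\rangle=0$,
$$
|\partial_t\langle v,g^t\rangle|=\tfrac1{2k}|\langle u,[L,\chi]g^t\rangle|\le Ce^{-ck}
$$
for $(x,\xi)\in N_i$ and $t$ between $0$ and $T_i$. Also, $g^{T_i}$ is exponentially small outside $\omega$. Hence $W_0v=W_{T_i}(1_\omega v)+O(e^{-ck})$ on $N_i$. The isometry property gives
$$
\|W_0v\|_{K_\rho\times\Lambda}\le C\|u\|_\omega+Ce^{-ck}.\tag{14}
$$

**Other frequencies.** Let $\Pi=\mathcal F^{-1}e^{-k(|\xi|^2-1)^2}\mathcal F$, and let $E$ be its radial convolution kernel. For a unit vector $\theta$ and $0<b\le1$,
$$
\operatorname{Re}\big((\xi+ib\theta)\cdot(\xi+ib\theta)-1\big)^2\ge(|\xi|^2-1-3b^2)^2-12b^2 .
$$
Shifting the contour therefore gives $|E(y)|\le Ck^de^{-kb|y|+12kb^2}$. With $b=\rho/24$ we get $\int_{|y|\ge\rho}|E|\le Ce^{-ck}$.

Let $E_0=1_{\{|y|<\rho\}}E$. By the spherical mean value formula for the Helmholtz equation, on $K_{2\rho}$ we have
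$$
E_0*v=\Big(\int E_0(y)e^{iky_1}dy\Big)v=\big(1+O(e^{-ck})\big)v.
$$
The last step uses that the multiplier equals $1$ on the unit sphere.

So $v-\Pi v$ is bounded in $L^2(\mathbb R^d)$ and exponentially small in $L^2(K_{2\rho})$. Moreover, $\mathcal F\Pi v$ is exponentially small outside $\{\frac34\le|\xi|\le\frac32\}$. Apply the first identity in (12) to $v-\Pi v$ and the second to $\Pi v$. This gives
$$
\|W_0v\|_{K_\rho\times\Lambda^c}\le Ce^{-ck}.\tag{15}
$$
By (12), $\|u\|_K\le C\|W_0v\|_{K_\rho\times\mathbb R^d}$. Thus (14) and (15) prove (13).

**Conclusion.** The function $e^{ks}u(x)$ is harmonic on $\Omega\times(-1,1)$. The classical interior Hölder estimate for harmonic functions [ARRV] gives
$$
\|u\|_K\le Ce^k\|u\|_\omega^{\beta_0}\|u\|_\Omega^{1-\beta_0},
$$
with $C$ and $\beta_0\in(0,1)$ independent of $k$. Combining this with (13),
$$
S^0\le C\delta+C\min\big(e^{-ck},\,e^k\delta^{\beta_0}\big).
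$$
Bound the minimum by a geometric mean with a small weight on the second entry. Lemma 5 then gives part 1.

### Part 2

Let the segment be $[x,x+\ell\xi]$ with $|\xi|=1$, and put
$$
w=k^{1/4}\int_0^\ell g^t_{x,\xi}\,dt .
$$
Then $Lw=-2ik^{5/4}(g^\ell-g^0)$. By (N), $\|w\|_\omega+\|Lw\|_\Omega\le Ce^{-ck}$.

Write $y=x+s\xi+k^{-1/2}z$ with $z\perp\xi$. The formula for $g^t$ gives $|w(y)|\le Ck^{(d-1)/4}e^{-c|z|^2}$, so $\|w\|_\Omega\le C$.

For $0<s<\ell$, substitute $t=s+k^{-1/2}r$. Dominated convergence gives
$$
k^{-(d-1)/4}|w(y)|\longrightarrow c_d(1+s^2)^{-(d-1)/4}e^{-|z|^2/(2(1+s^2))},\qquad c_d>0.
$$
The segment meets the open set $B$, so Fatou's lemma gives $\liminf_{k\to\infty}\|w\|_B>0$.

After normalizing $w$ and decreasing $c$, this proves part 2 for large $k$. For bounded $k$ it follows from $S\ge c\delta$. ∎

## 7. The corollaries and two examples

**Proof of Corollary 3.** Put $\Phi(\kappa,\tau)=-\tau^{-1}\log S(\kappa\tau,e^{-\tau})$. Theorem 1 says that $\Phi(\kappa',\tau)\to a(\kappa)$ whenever $\kappa'\to\kappa$ and $\tau\to\infty$. This forces $a$ to be continuous and the convergence to be locally uniform.

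For $\kappa\ge1/c$, Theorem 2 gives $\Phi=1+O(1/\tau)$ under (R) and $\Phi=O(1/\tau)$ under (N), uniformly in $\kappa$. So the convergence is uniform on $[0,\infty)$, and the statement about Hölder exponents follows.

A line missing the connected set $\omega$ leaves it in an open half-plane, and so misses $\operatorname{conv}\omega$. Conversely, every point outside $\operatorname{conv}\omega$ lies on a line missing it, and the same holds for its closure. This proves the statements for convex $\Omega$. ∎

**Proof of Corollary 4.** Put $e=u-u_h$ and $M=k^{-2}(\|u\|_*+\varepsilon/h)$. The proof of [BNO, Theorem 3] establishes, without using its geometric hypothesis, that
$$
\|e\|_\omega+\|Le\|_{H^{-1}(\Omega)}\le Ck^2hM,\qquad\|e\|_\Omega\le CM .
$$
Hence $\|e\|_B\le CM\,S(k,k^2h)$. Part 1 follows from Theorem 2, or from $S\le1$ when $k^2h>1$. The upper bound in part 2 follows from Theorem 1.

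For optimality, let $u$ be an extremal solution from Theorem 1. Both $u/2$ and $-u/2$ belong to the stated class and are consistent with zero data. Any method therefore errs by at least $\|u\|_B/2$ on one of them. ∎

**Concentric discs.** Let $\omega=\{|x|<r_1\}$ and $\Omega=\{|x|<r_0\}$. Then
$$
\alpha_\kappa(x)=\int_{|x|}^{r_0}\Big(\frac{m^2}{s^2}-\kappa^2\Big)_+^{1/2}ds,
$$
where $m>0$ is fixed by $\alpha_\kappa=1$ on $|x|=r_1$. Indeed, $-mx/|x|^2$ is divergence free and is a subgradient of $j_\kappa$ at $\nabla\alpha_\kappa$. For $\kappa=0$ this is Hadamard's three-circles exponent. For $\kappa>0$ it agrees with Debye's asymptotics for Bessel functions of order $m\tau$.

**The geometry of [BNO, Lemma 2] in the plane.** Here $D$ is a half-disc, and $\alpha_0=2-2\theta/\pi$, where $\theta(x)$ is the angle that the diameter of $D$ subtends at $x$. The sublevel sets of $\alpha_0$ are circular segments and hence convex. Since $\alpha_0$ is harmonic,
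$$
F[\alpha_0]=(1-\mu)(\alpha_0)_{\perp\perp}\ge0.
$$
By (2) and Lemma 7, $\alpha_\kappa\ge\alpha_0$ for every $\kappa$. So the supremum of the admissible exponents in that lemma is exactly $\inf_B\alpha_0$. The true exponent $a(\kappa)$ is never smaller than this, and it equals $1$ for all large $\kappa$.

**Scope.** Theorem 1 determines the exponent, not the factors hidden in $\delta^{o(1)}$. I do not obtain a formula at intermediate $\kappa$ when $d\ge3$ or when $\omega$ is disconnected. Theorem 2 applies in both of those cases.

## References

- [ARRV] G. Alessandrini, L. Rondi, E. Rosset, S. Vessella, *The stability for the Cauchy problem for elliptic equations*, Inverse Problems 25 (2009).
- [BDE] E. Burman, G. Delay, A. Ern, *A hybridized high-order method for unique continuation subject to the Helmholtz equation*, SIAM J. Numer. Anal. 59 (2021).
- [BLR] C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992).
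- [BM] S. M. Berge, E. Malinnikova, *On the three ball theorem for solutions of the Helmholtz equation*, Complex Anal. Synerg. 7 (2021).
- [BNO] E. Burman, M. Nechita, L. Oksanen, *Unique continuation for the Helmholtz equation using stabilized finite element methods*, J. Math. Pures Appl. 129 (2019).
- [BNO2] E. Burman, M. Nechita, L. Oksanen, *Optimal approximation of unique continuation*, Found. Comput. Math. (2025).
- [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.
- [HI] T. Hrycak, V. Isakov, *Increased stability in the continuation of solutions to the Helmholtz equation*, Inverse Problems 20 (2004).
- [J] F. John, *Continuous dependence on data for solutions of partial differential equations with a prescribed bound*, Comm. Pure Appl. Math. 13 (1960).
- [KSU] C. Kenig, J. Sjöstrand, G. Uhlmann, *The Calderón problem with partial data*, Ann. of Math. 165 (2007).
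- [LL] J. Le Rousseau, G. Lebeau, *On Carleman estimates for elliptic and parabolic operators*, ESAIM Control Optim. Calc. Var. 18 (2012).
- [M] A. Martinez, *An Introduction to Semiclassical and Microlocal Analysis*, Springer, 2002.
- [MT] R. Magnanini, G. Talenti, *On complex-valued solutions to a two-dimensional eikonal equation. II. Existence theorems*, SIAM J. Math. Anal. 34 (2003).
- [R] J. Ralston, *Gaussian beams and the propagation of singularities*, MAA Stud. Math. 23 (1982).
- [SI] D. A. Subbarayappa, V. Isakov, *On increased stability in the continuation of the Helmholtz equation*, Inverse Problems 23 (2007).
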